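\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{uthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
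\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Regularity of vertex operator subalgebras of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a conformal subalgebra of finite index in a non-negatively graded $C_2$-cofinite vertex operator algebra $T$ is $C_2$-cofinite, and that it is regular when $T$ is simple, regular and self-dual. The fixed points of any finite group have finite index, and so do subalgebras whose inclusion is governed by an arbitrary braided fusion category. As an application, we solve the coset rationality problem: the commutant of a strongly rational subalgebra of a strongly rational vertex operator algebra is strongly rational. No unitarity is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

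Let $T$ be a regular vertex operator algebra (VOA), so that every weak $T$-module is a direct sum of simple ordinary modules. One expects a subalgebra $V$ to inherit regularity whenever it is large enough in $T$. The two classical instances are the orbifold problem and the coset problem. In the first, $V=T^G$ for a finite group $G$. In the second, $V=A\otimes C$, where $A$ is a regular subalgebra and $C$ is its commutant. Our main theorem treats both as cases of a statement about subalgebras of finite index.

Carnahan and Miyamoto \cite{CM} proved that $T^G$ is regular when $G$ is solvable and $T$ is simple, non-negatively graded and self-dual. They relied on Miyamoto's theorem that $C_2$-cofiniteness passes to the fixed points of a cyclic group \cite{M2}. For strongly rational $T$, McRae \cite{Mc2} reduced the case of an arbitrary finite group to the $C_2$-cofiniteness of $T^G$. This was announced in \cite{M3}, and was recently established by Riesen \cite{R}. Sun and Yang \cite{SY} then removed self-duality for $T$ of CFT type. In the absence of a group, the general results have been conditional. McRae showed that semisimplicity descends under suitable tensor-categorical hypotheses \cite{Mc3}, and that a coset is strongly rational provided it is $C_2$-cofinite \cite{Mc4}. To our knowledge, the $C_2$-cofiniteness of cosets was known only for special families, such as those of \cite{ACL,CKLR}. For conformal nets, the descent of complete rationality along inclusions of finite index is a theorem of Longo \cite{Lo}.

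Roughly speaking, we say that $V$ has finite index in $T$ if $T$ belongs to a system of $V$-modules and intertwining operators indexed by a braided fusion category. The precise condition is Definition \ref{def:index}. It holds whenever $T$ lies in a fusion category of $V$-modules with its vertex tensor structure. However, it asks neither for tensor products of $V$-modules nor for any cofiniteness of $V$, and for this reason we can verify it directly for orbifolds and cosets.

Most of the work goes into proving that $V$ is $C_2$-cofinite. In the orbifold case the relevant correlation functions are rational, and Riesen bounds their degrees using constant-coefficient differential equations and invariant theory. For a general fusion category they are multivalued, and we use an extremal argument instead. Suppose that $\theta$ is a nonzero functional on $V/C_2(V)$ of large weight $N$. We nearly maximize the correlation functions of $\theta$, suitably weighted, over the number, positions and types of the inserted fields. The $C_2$-cofiniteness of $T$ forces the resulting points to be few and well separated. We join them by a tree and cut every edge by inserting a pair of dual fields. Each of the remaining pieces is then a field of $V$. When all the pieces shrink, the correlation function vanishes to order roughly $N$, and the Schwarz lemma contradicts maximality.

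Several ingredients have antecedents. Riesen \cite{R} also inserts auxiliary pairs whose leading operator product coefficient is the vacuum, and the use of rigidity for operators internal to $T$ appears in \cite{M3}. Our fusion systems are a variant of Huang's intertwining operator algebras \cite{H1}. The randomly shifted grid in \S\ref{sec:norms} is a device from geometric algorithms \cite{Ar}. The separation argument in \S\ref{sec:extremal} was suggested by the incompressibility of Laughlin states \cite{LRY}. The passage from cofiniteness to regularity adapts arguments of \cite{KO,Mc1,Mc3}, and a growth argument of Etingof and Penneys \cite{EP} takes the place of the genus one analysis in \cite{CM}.

It is expected that a conformal subalgebra $V$ of a strongly rational VOA $T$ is strongly rational as soon as $T$ is a finite direct sum of simple $V$-modules (see the introduction of \cite{Mc4}). We do not prove this. By Corollary \ref{cor:iff}, what remains is to show that such a subalgebra has finite index.

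The paper is organized as follows. In \S2 we fix notation and list the results we quote. In \S3 we define finite index and prove three lemmata on correlation functions. We prove cofiniteness in \S4 and regularity in \S5. In \S6 we show that coset inclusions have finite index.

\subsection{Main results}

All VOAs in this paper are non-negatively graded.

\begin{uthm} (Theorem \ref{thm:c2})
A conformal subalgebra of finite index in a $C_2$-cofinite VOA is $C_2$-cofinite.
\end{uthm}

Our main theorem places the same hypotheses on $T$ as \cite{CM}. In particular, $T_0$ may have dimension greater than one.

\begin{uthm} (Theorem \ref{thm:main} and Corollary \ref{cor:orbifold})
Let $T$ be a simple regular VOA with a nonsingular invariant bilinear form. Then every conformal subalgebra of finite index in $T$ is regular. In particular, $T^G$ is regular for every finite group $G$ of automorphisms.
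\end{uthm}

The following application has no index hypothesis.

\begin{uthm} (Theorem \ref{thm:coset})
Let $T$ be a simple $C_2$-cofinite VOA of CFT type. Let $A\subseteq T$ be a vertex subalgebra that is strongly rational for a conformal vector $\omega_A\in T_2$ with $L(1)\omega_A=0$. Then the commutant of $A$ in $T$ is simple and $C_2$-cofinite. If $T$ is strongly rational, then so is the commutant.
\end{uthm}

\section{Notation conventions}

We work over $\bC$ and write $Y(u,z)=\sum u_nz^{-n-1}$. A subalgebra is conformal if it has the same conformal vector. A VOA $T$ is of CFT type if $T_0=\bC\unit$. It is strongly rational if it is also simple, regular and self-dual. It is $C_2$-cofinite if the span $C_2(T)$ of the vectors $u_{-2}v$ has finite codimension. For a graded module $W$, we write $W'$ for the contragredient, $\overline W$ for $\prod_hW_h$, and $P_h$ for the projection to $W_h$.

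We will use the following known results.
\begin{enumerate}
\item[(Q1)] A regular VOA is $C_2$-cofinite \cite{L2}. A $C_2$-cofinite VOA is spanned by the vectors $v^1_{i_1}\cdots v^n_{i_n}\unit$ with $i_1<\dots<i_n<0$, where the $v^j$ lie in a fixed finite set of homogeneous vectors (\cite{GN}, \cite[Lemma 2.4]{M1}).
\item[(Q2)] If $T$ is simple and $w\in T$ is nonzero, then the vectors $v_nw$ span $T$ \cite{DM1}.
\item[(Q3)] In any VOA $V$, we have $u^1_{i_1}\cdots u^n_{i_n}\unit\in C_2(V)$ whenever $\sum_j(-i_j-1)>0$. This is a basic property of Li's filtration \cite{L3}.
\item[(Q4)] Let $V$ be $C_2$-cofinite, and let $\cD$ be the category of finitely generated logarithmic $V$-modules. Then $\cD$ has finitely many simple objects, all its objects have finite length, and it is braided monoidal with a right exact product $\boxtimes$. If all simple objects of $\cD$ are projective, then $V$ is regular. See \cite{H3} and \cite[Lemmata 3.1, 3.3, Proposition 3.7]{CM}. The variant $C_2^0$ used in \cite{CM} is equivalent to $C_2$-cofiniteness, by (Q1) and the identity $2v_{-3}=(L(-1)v)_{-2}$.
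\item[(Q5)] An algebra in a fusion category that has no nonzero nilpotent ideal has a semisimple category of modules \cite[Theorem 7.1]{CSZ}. It is then separable \cite[Proposition 2.7]{DMNO}.
\end{enumerate}

Let $\cC$ be a braided fusion category with unit $I$, braiding $\beta$, and duality maps $\ev:X^*\otimes X\to I$ and $\coev:I\to X\otimes X^*$. Simple objects are always taken from a fixed finite set of representatives. Let $\Conf_n$ be the space of $n$-tuples of distinct points of $\bC$. If the points $z_i$ are labelled by objects $X_i$, we write $X_z$ for the tensor product of the labels, taken in decreasing lexicographic order of $(\operatorname{Re}z_i,\operatorname{Im}z_i)$ and bracketed from the right. A path in $\Conf_n$ determines a braid, and hence an isomorphism between the objects at its ends. We call this isomorphism transport, and we always use it to compare the values of a function at different configurations.

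Suppose that a convex set $D$ contains some of the points. Contracting these linearly towards a point $c\in D$ identifies $X_z$ with the object of the configuration in which they are replaced by $c$, labelled by their tensor product. We can therefore apply a morphism of $\cC$ ``inside $D$''. By coherence and naturality, this commutes with transport outside $D$ and with morphisms applied inside convex sets disjoint from $D$.

\section{Subalgebras of finite index}

\subsection{Fusion systems}

\begin{defn} \label{def:system}
A \emph{fusion system} over a simple VOA $V$ consists of the following data.
\begin{itemize}
\item A braided fusion category $\cC$.
\item A linear functor $M$ from $\cC$ to ordinary $V$-modules with $M(I)=V$. All weights are bounded below and lie in $\frac1k\bZ$ for a fixed integer $k\geq1$.
\item Vectors $\Phi(w_1,\dots,w_n;z)\in\overline{M(X_z)}$ for $w_i\in M(X_i)$ and $z\in\Conf_n$. They are multilinear in the $w_i$, natural in the $X_i$, and unchanged when the triples $(X_i,w_i,z_i)$ are permuted. Each weight component is holomorphic in $z$.
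\end{itemize}
We impose four conditions.
\begin{enumerate}
\item[(F1)] $\Phi(w;0)=w$, and $\Phi(u,w;z,0)=Y(u,z)w$ for $u\in V$. An insertion of $\unit$ may be omitted. Applying $\partial/\partial z_i$ is the same as applying $L(-1)$ to $w_i$.
\item[(F2)] $P_h\Phi(w;\lambda z)=\lambda^{h-\sum\wt w_i}P_h\Phi(w;z)$ for homogeneous $w_i$, as $\lambda$ moves along any path from $1$ in $\bC^\times$.
\item[(F3)] If $z_1,\dots,z_r$ are all strictly closer to $c$ than the other points, then
\[ \Phi(w;z)=\sum_h\Phi\bigl(P_h\Phi(w_1,\dots,w_r;z_1-c,\dots,z_r-c),w_{r+1},\dots;c,z_{r+1},\dots\bigr), \]
with absolute convergence in each weight space.
\item[(F4)] Every $M(X)$ is semisimple. If $X\ne I$ is simple, then $V$ does not occur in $M(X)$. If $X$ is simple and $M(X)\neq0$, then the component in $\overline{M(I)}$ of the map $\Phi(-,-;1,0):M(X)\otimes M(X^*)\to\overline{M(X\otimes X^*)}$ is nonzero.
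\end{enumerate}
\end{defn}

If we multiply the displacements $z_1-c,\dots,z_r-c$ by $\lambda$, then (F2) turns the right side of (F3) into a Laurent series in $\lambda^{1/k}$, with exponents $h-\sum_{i\le r}\wt w_i$. Since $\Phi$ is holomorphic, it is enough to check (F3) for small $\lambda$ and for an open set of the other parameters. For the same reason, we may expand several disjoint clusters at once.

\begin{defn} \label{def:index}
A conformal subalgebra $V\subseteq T$ has \emph{finite index} if $V$ is simple, and there are a fusion system over $V$, an object $B$ and a morphism $\mu:B\otimes B\to B$ such that $T=M(B)$ as a $V$-module and $Y(v,z)w=M(\mu)\Phi(v,w;z,0)$ for $v,w\in T$ and $z>0$.
\end{defn}

In this situation, (F4) shows that there is a $V$-module projection $T\to V$ induced by a morphism $B\to I$. We write $Y_T(v_1,\dots,v_n;z)\in\overline T$ for the continuation of $Y(v_1,z_1)\cdots Y(v_n,z_n)\unit$, whose weight components are rational functions. It satisfies (F1)--(F3) with all labels trivial.

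\begin{exam} \label{ex:tensor}
Let $V$ be simple, and let $\cC$ be the category of finite direct sums of modules from a finite list of simple ordinary $V$-modules. Suppose that $\cC$ is a rigid braided tensor category under the Huang--Lepowsky construction. This includes the usual hypothesis that products of intertwining operators converge and continue analytically over $\Conf_n$. Let $M$ be the inclusion functor, and let $\Phi$ be the continuation of the product $\cY(w_1,z_1)\cdots\cY(w_n,z_n)\unit$ of tensor product intertwining operators.

The weights are rational by Vafa's theorem on the order of the twist. Symmetry is the statement that the braiding of $\cC$ describes the continuation of these products. Conditions (F1) and (F2) are standard properties of intertwining operators. For (F3), we translate $c$ to $0$ and put the cluster at the right end of the product. Condition (F4) holds because tensor product intertwining operators are surjective. Thus $V$ has finite index in every conformal extension that lies in $\cC$. If $V$ is strongly rational, this applies to its whole module category, by \cite{H1,H2}.
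\end{exam}

\begin{exam} \label{ex:group}
Let $G$ be a finite group of automorphisms of a simple VOA $T$. Take $\cC=\operatorname{Rep}G$ and $M(X)=(T\otimes X)^G$, and let $\Phi$ be induced by $Y_T$. Then (F1)--(F3) are inherited from $T$. By \cite{DLM}, the VOA $T^G$ is simple, and the modules $M(X)$ for simple $X$ are simple and pairwise non-isomorphic. The last part of (F4) follows by writing $\unit$ as in (Q2) and averaging over $G$. Taking $B$ to be the algebra of functions on $G$, we see that $T^G$ has finite index in $T$.
\end{exam}

\subsection{Analytic lemmata}

We fix a fusion system over $V$. For $u\in V$, the function $x\mapsto P_h\Phi(u,a,b;x,z,0)$ is single-valued. By (F1) and (F3), it is rational, and its expansions at $\infty$, $0$ and $z$ are the three terms of the Jacobi identity. Hence $\Phi(a,b;z,0)$ is an intertwining operator.

\begin{lem} \label{lem:pairs}
Let $X$ be simple with $M(X)\ne0$. There are finitely many homogeneous vectors $a_l\in M(X)$ and $b_l\in M(X^*)$ such that
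\begin{equation} \label{eq:pair}
\sum_l d^{\wt a_l+\wt b_l}\,\Phi(a_l,b_l;d,0)=M(\coev)\unit+\sum_{h>0}d^hv_h,\qquad \wt v_h=h.
\end{equation}
Moreover, the simple objects with $M(X)\neq0$ are the simple objects of a fusion subcategory.
\end{lem}

\begin{proof}
The coefficients of the operators $\Phi(a,b;z,0)$ span a submodule $W$ of $M(X\otimes X^*)$. By (F4), it contains the unique copy $M(\coev)V$ of $V$. The image of $a\otimes b\mapsto\sum_{h\le0}P_h\Phi(a,b;1,0)$ is stable under $L(0)$, since
\[ L(0)\Phi(a,b;1,0)=\Phi((L(0)+L(-1))a,b;1,0)+\Phi(a,L(0)b;1,0). \]
This image is therefore $W_{\le0}$, and it contains $M(\coev)\unit$. This gives \eqref{eq:pair} for $d=1$, and (F2) gives it for all $d$.

In particular, $M(X^*)\neq0$. Let $\pi:X^*\otimes X'\to X''$ be nonzero, with $X'$ and $X''$ simple, and let $0\neq w\in M(X')$. As $d\to0$,
\[ \sum_l d^{\wt a_l+\wt b_l}M(1\otimes\pi)\Phi(a_l,b_l,w;1+d,1,0)\longrightarrow M\bigl((1\otimes\pi)(\coev\otimes1)\bigr)w. \]
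The limit is nonzero, because a nonzero morphism out of $X'$ has a left inverse. Expanding the cluster $(b_l,w)$ by (F3), we conclude that $M(X'')\neq0$.
\end{proof}

We pass to this subcategory, so that $M(X)\neq0$ for all simple $X$. We also fix the vectors $a_l,b_l$ for each simple $X$.

\begin{lem} \label{lem:growth}
Fix $w_1,\dots,w_n$ and $h$, and fix a norm on each of the finitely many spaces $M(X_z)_h$. Then the norm of $P_h\Phi(w;z)$ is bounded by a polynomial in $\max|z_i|$ and $\max|z_i-z_j|^{-1}$.
\end{lem}

\begin{proof}
By (F2), we may assume that $|z_i|\le1$. The Fulton--MacPherson blow-up of the diagonals \cite{FM} is proper over $\bC^n$, and the complement of $\Conf_n$ in it is a divisor with normal crossings. At a general point of each component, the scale $\lambda$ of a colliding cluster is a transverse coordinate. By (F3), our function is meromorphic in $\lambda^{1/k}$ there, with a pole of bounded order. So in any polydisc where the divisor is $t_1\cdots t_r=0$, the function is a fixed power of $t_1\cdots t_r$ times a function holomorphic in the $t_i^{1/k}$ and the remaining coordinates. The sets on which the lexicographic order is constant are semialgebraic, so only finitely many identifications of $X_z$ occur near any point. The bound follows by compactness.
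\end{proof}

The next lemma is the only place where the cofiniteness of $T$ is used.

\begin{lem} \label{lem:short}
Suppose that $V$ has finite index in a $C_2$-cofinite VOA $T$. There is a finite set $S$ of homogeneous vectors with simple labels that has the following property. For every simple $X$, the space $M(X)_h$ is spanned by vectors
\[ M(f)P_h\Phi(s_1,\dots,s_n;z),\qquad s_i\in S,\quad f:X_z\to X,\quad n=O(\sqrt{|h|+1}). \]
\end{lem}

\begin{proof}
Call such a vector a product of length $n$. Let $S$ consist of $\unit$, all the $a_l$ and $b_l$, and the components of the vectors in (Q1) under a decomposition of $B$ into simple objects. Suppose that $v$ is a product of length $n$ and $s\in S$. By (F3), each $P_h\Phi(s,v;1,0)$ is a Laurent coefficient of a function whose values are products of length $n+1$, so it is a linear combination of them. A monomial in (Q1) has weight at least $\binom n2$. Hence $T_j$, and by projection $V_j$, is spanned by products of length $O(\sqrt{j+1})$.

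It remains to show that $M(X)_h$ is spanned by the vectors $P_h\Phi(a_l,u;1,0)$ with $u\in V$ of weight $O(|h|+1)$. We use the classical Wronskian bound for orders of vanishing. Let $\varphi$ be a nonzero functional on $M(X)_h$, and choose $w\in M(X)_h$ with $\varphi(w)=1$. For $0<y<1$, set
\[ g_l(y)=\varphi\bigl(M(1\otimes\ev)P_h\Phi(a_l,b_l,w;1,y,0)\bigr). \]
By \eqref{eq:pair} and rigidity, $\sum_l(1-y)^{\wt a_l+\wt b_l}g_l(y)\to1$ as $y\to1$. So some $g=g_l$ is nonzero.

Its continuations over $\bC\setminus\{0,1\}$ are obtained by replacing $1\otimes\ev$ with other morphisms. They therefore span a space of dimension $r\le\dim\Hom(X\otimes X^*\otimes X,X)$. By (F2) and (F3), every function in this space has exponents at least $-h-O(1)$ at $0$ and at least $-O(1)$ at $1$, and its expansion at $\infty$ has degree at most $h+O(1)$. Take a basis that begins with $g$. Monodromy multiplies its Wronskian by constants, so the Wronskian has the form $y^\alpha(1-y)^{\alpha'}p(y)$ with $p$ a nonzero polynomial. The sum of its orders at $0$ and $1$ is at most its degree at $\infty$. Thus
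\[ \operatorname{ord}_0g-(r-1)h\le rh+O(1). \]
On the other hand, (F3) gives
\[ g(y)=\sum_jy^{j-h-\wt b_l}\varphi\bigl(P_h\Phi(a_l,u_j;1,0)\bigr),\qquad u_j\in V_j. \]
Hence a term with $j=O(|h|+1)$ is nonzero. Since $\varphi$ was arbitrary, this proves the claim.
\end{proof}

\section{Cofiniteness of the subalgebra}

This section is devoted to the following theorem.

\begin{thm} \label{thm:c2}
If $V$ has finite index in a $C_2$-cofinite VOA $T$, then $V$ is $C_2$-cofinite.
\end{thm}

\subsection{Norms on fusion spaces} \label{sec:norms}

For a finite subset $Z\subset\bC$ labelled by simple objects, put $\cH(Z)=\Hom(I,X_Z)$. In particular, $\cH(\emptyset)=\bC$. The braiding need not be unitary, so we first construct norms on these spaces for which a local change has bounded effect, however many points there are.

For a closed disc $D$, let $D^+$ be the concentric disc whose radius is $1.1$ times as large. Suppose that $Z$ and $Z'$ agree outside $D$, have no points in $D^+\setminus D$, and each have at most $r$ points in $D$. A nonzero morphism $\phi:X_{Z\cap D}\to X_{Z'\cap D}$ then induces a map $\cH(Z)\to\cH(Z')$, which we call a \emph{move of size $r$}. For each $r$, the morphism $\phi$ lies in one of finitely many vector spaces. We fix a norm $|\cdot|$ on each of them.

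\begin{prop} \label{prop:norms}
There are constants $K_r$, depending only on $\cC$ and $r$, and norms $\|\cdot\|$ on the spaces $\cH(Z)$, such that every move of size $r$ has operator norm at most $K_r|\phi|$. The norms are invariant under $z\mapsto tz$ for $t>0$, and the norm on $\cH(\emptyset)$ is the absolute value.
\end{prop}

\begin{proof}
Define the cost of a sequence of moves to be the product of the corresponding numbers $K_r|\phi|$. A sequence from $\emptyset$ to $\emptyset$ composes to a scalar. It suffices to choose the $K_r$ so that this scalar is always bounded in absolute value by the cost. Indeed, we then let $\|\xi\|$ be the supremum of $|\Lambda(\xi)|/\operatorname{cost}(\Lambda)$ over all sequences $\Lambda$ from $Z$ to $\emptyset$. This is finite, because a nonzero $\xi$ is itself a move from $\emptyset$ to $Z$. It is a norm, because every nonzero functional on $\cH(Z)$ is a move to $\emptyset$. The stated properties follow at once.

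Fix a sequence from $\emptyset$ to $\emptyset$. After translating and rescaling, all its discs $D^+$ lie in $[0,1]^2$. Choose $\gamma$ uniformly at random in $[0,1]^2$, and consider the dyadic subsquares of $\gamma+[-1,1]^2$. Almost surely, none of our points lies on the boundary of such a square. Fix a decomposition into simple objects of each product of two simple objects, using the unit constraint if one factor is $I$. For a dyadic square $Q$, the object $X_{Z\cap Q}$ is identified with the product of the objects of its four quarters. By recursion we obtain a decomposition of every $X_{Z\cap Q}$ into simple objects, and hence a basis of $\cH(Z)$. We estimate each move in the $\ell^1$-norms for these bases.

Consider a move of size $r$ in a disc $D$ of radius $\rho$. Let $Q$ be the smallest dyadic square containing $D^+$, and let $j$ be the least positive integer such that $Q$ has side at most $2^j\rho$. If $j>i$, then $D^+$ meets a line of a grid with spacing greater than $2^{i-1}\rho$. This has probability $O(2^{-i})$.

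Starting with $Q$, repeatedly subdivide those squares that meet $D$ and have side greater than $\rho/20$. There are $O(j)$ levels, and boundedly many squares are subdivided at each level. We obtain a partition of $Q$ into $O(j)$ squares, each of which is disjoint from $D$ or contained in $D^+$. By naturality, the matrix of the move is block diagonal with respect to the choices of summands made outside $Q$, in squares strictly containing $Q$, and inside the squares disjoint from $D$. To compute a block, we may replace the contents of each square disjoint from $D$ by one point with a simple label. This leaves $s=O(j+r)$ points in $Q$.

For these $s$ points, we pass from the dyadic bracketing to one in which the points of $D$ are bracketed together by means of $O(s)$ linear contractions and their inverses. During each of them, a given pair changes order a bounded number of times. So we need $O(s^3)$ braidings of adjacent simple objects, and $O(s^4)$ associators. Each braiding or associator is block diagonal, with blocks from a fixed finite set. In the final bracketing, the move is $1\otimes\phi\otimes1$. Consequently, the logarithm of its operator norm is at most
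\[ \log|\phi|+O_r(1)+O((j+r)^4). \]
The expectation of this bound is at most $\log|\phi|+\log K_r$ for a suitable $K_r$. Our scalar is independent of $\gamma$ and is bounded by the product of these operator norms. We finish by taking logarithms and expectations.
\end{proof}

\begin{cor} \label{cor:transport}
Suppose that $m$ of the points move for unit time with bounded speed, and that the distance from each of them to all other points stays bounded below. Then transport has norm at most $e^{O(m)}$, with a constant depending only on $\cC$ and the two bounds.
\end{cor}

\begin{proof}
The motion is homotopic to a succession of $O(m)$ small displacements of a single point. Each of these is a move of size $1$ with $\phi$ the identity.
\end{proof}

\subsection{Extremal states} \label{sec:extremal}

We first fix some constants, and the order of the choices matters. Let $K$ be the maximum of $K_2|\phi|$ over all composites $\phi$ of at most $2k+1$ braidings or inverse braidings of two simple objects. Choose $\kappa$ so large that
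\begin{equation} \label{eq:kappa}
2K\sum_{j\in\frac1k\bZ,\ j\ge\kappa-1}(2/3)^j\le\frac16,
\end{equation}
and so that the \emph{charge} $e(w)=\wt w+\kappa$ of every homogeneous vector is at least $1$. Next choose a large number $H$, and let $\cB$ be the union of homogeneous bases of the spaces $M(X)_{\le H}$ for simple $X$. We take $H$ to exceed the weights of all vectors in $S$. We also require the products in Lemma \ref{lem:short} to have total charge at most $h$ when $h>H$. Then, for every $h$ and every simple $X$,
\begin{equation} \label{eq:split}
M(X)_h=\operatorname{span}\Bigl\{M(f)P_h\Phi(w;\zeta)\ :\ w_i\in\cB,\ |\zeta_i|\le1,\ \sum e(w_i)\le h+\kappa\Bigr\}.
\end{equation}
For $h\le H$, a single insertion suffices.

Suppose that Theorem \ref{thm:c2} is false. Then for arbitrarily large $N$ there is a nonzero functional $\theta$ on $V_N$ that vanishes on $C_2(V)\cap V_N$. For the rest of this section, $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$, and implied constants depend only on the data fixed so far. Since $\cC$ is semisimple, there is a unique vector $F(w;z)\in\Hom(I,X_z)$ such that
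\[ f\circ F(w;z)=\theta\bigl(M(f)P_N\Phi(w;z)\bigr)\qquad\text{for all } f:X_z\to I. \]
The function $F$ inherits the expansions (F2) and (F3).

A \emph{state} is a pair $(w;z)$ with $n\geq1$, $w\in\cB^n$ and $z\in\Conf_n$, whose charges $e_i=e(w_i)$ satisfy $\sum e_i\le N^{4/5}$. Put
\[ \epsilon=(\log N)^{-2},\qquad q(z)=\exp\sqrt{1+|z|^2/N},\qquad \ell(z)=\max(0,-\log|z|), \]
and define the \emph{energy} of a state by
\[ E(w;z)=N^{1/5}\sum_ie_i+\epsilon N\log\sum_ie_i\,q(z_i)+\epsilon\sum_{i<j}e_ie_j\,\ell(z_i-z_j)^2. \]
The first term penalizes insertions, the second confines the points, and the third suppresses the singularities of $F$. We will use the estimates
\begin{equation} \label{eq:derivatives}
|\nabla q|\le q/\sqrt N,\qquad|\Delta q|=O(q/N),\qquad \Delta(\ell^2)=2|z|^{-2}\,1_{|z|<1}\ \text{ on }\bC^\times.
\end{equation}
The last identity holds in the sense of distributions, since $\ell^2$ is continuously differentiable on $\bC^\times$.

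For fixed $N$, only finitely many tuples $w$ occur in states. Proposition \ref{prop:norms} gives $\|F\|\le K_n|F|$, so by Lemma \ref{lem:growth} the supremum of $\|F\|e^{-E}$ over all states is finite. It is positive for large $N$, by Lemma \ref{lem:short}. We rescale $\theta$ to make it equal to $1$. Thus
\begin{equation} \label{eq:upper}
\|F\|\le e^{E}\quad\text{for every state}.
\end{equation}
We now fix a state $(w;z)$, with $n$ points, such that
\begin{equation} \label{eq:lower}
\|F(w;z)\|\ge\tfrac12e^{E(w;z)}.
\end{equation}

\begin{lem} \label{lem:separation}
Put $\nu_i=1/n+q(z_i)/\sum_je_jq(z_j)$. For large $N$, we have $\nu_i|z_i-z_j|^2\ge8$ for all $i\neq j$.
\end{lem}

\begin{proof}
Suppose not, and number the points so that $(i,j)=(1,2)$ minimizes $\nu_i|z_i-z_j|^2$. Let $\delta=|z_1-z_2|$ and $c=(z_1+z_2)/2$. We have $\delta^2<8n\le8N^{4/5}$. By \eqref{eq:derivatives}, every $z_i$ within distance $2+2\delta$ of $c$ satisfies $\nu_i=(1+o(1))\nu_1$. By minimality, such a point has distance at least $(1-o(1))\delta$ from all other points. The parallelogram law and a packing estimate then give
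\begin{equation} \label{eq:packing}
|z_j-c|\ge0.85\,\delta\ \ (j>2),\qquad\sum_{j>2,\ |z_j-c|\le2+2\delta}\frac{\delta^2}{|z_j-c|^2}=O(\log N).
\end{equation}

\emph{Dilating the pair.} For $|\lambda|\le1.6$, let $z(\lambda)$ be obtained by replacing $z_i$ with $c+\lambda(z_i-c)$ for $i=1,2$. Let $\psi(\lambda)$ be the expression $E(w;z(\lambda))$, with the summand $\epsilon e_1e_2\ell(z_1-z_2)^2$ held at its value for $\lambda=1$. Then $\psi$ is defined on the whole disc. By \eqref{eq:derivatives}, the second term of the energy contributes $O(\epsilon\delta^2\nu_1)=O(\epsilon)$ to $\Delta\psi$. By \eqref{eq:packing}, the third term contributes $O(\epsilon\log N)$. Hence $\Delta\psi=o(1)$ uniformly. Solving the Dirichlet problem, we obtain a holomorphic function $\chi$ on $|\lambda|<1.6$ with $\psi=\operatorname{Re}\chi+o(1)$.

Transport $F(w;z(\lambda))$ back to $z$, and write
\[ F(w;z(\lambda))=\sum_jF_j\lambda^j,\qquad e^{-\chi(\lambda)}F(w;z(\lambda))=\sum_jG_j\lambda^j, \]
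where $j\in\frac1k\bZ$ and $j\ge-O(1)$. When $|\lambda|=3/2$, the state $(w;z(\lambda))$ has energy $\psi(\lambda)-\eta$, where
\[ \eta=\epsilon e_1e_2\bigl(\ell(\delta)^2-\ell(3\delta/2)^2\bigr)\ge0. \]
For $0\le\arg\lambda\le2\pi k$, transport back to $z$ takes place in the disc of radius $0.75\delta$ about $c$. By \eqref{eq:packing} it is a move of size $2$, so its norm is at most $K$. From \eqref{eq:upper} and Cauchy's estimate, we get
\[ \|G_j\|\le2Ke^{-\eta}(2/3)^j. \]
On the other hand, \eqref{eq:lower} gives $\sum_j\|G_j\|\ge1/3$.

We draw two conclusions. First, $\eta=O(1)$. Thus $\epsilon\ell(\delta)=O(1)$, and $|\log\delta|=O(\log^2N)$. It follows that $|\nabla\psi|=O(N)$, so the Taylor coefficients of $\chi-\chi(0)$ are $O(N)$. Second, \eqref{eq:kappa} shows that $\sum_{j<\kappa-1}\|G_j\|\ge1/6$. This sum involves only boundedly many $F_j$ and boundedly many Taylor coefficients of $e^{-\chi}$. Therefore
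\begin{equation} \label{eq:low}
\|F_j\|\ge N^{-O(1)}e^{\psi(0)}\qquad\text{for some }j<\kappa-1.
\end{equation}

\emph{Replacing the pair.} Let $h=\wt w_1+\wt w_2+j$. Decompose the product of the labels of $w_1$ and $w_2$ into simple objects. By (F2) and (F3), $F_j$ is $\delta^j$ times a sum of boundedly many terms. Each term is obtained by a move of bounded norm from
\[ F(v,w_3,\dots,w_n;c,z_3,\dots,z_n), \]
where $v$ is a component of $P_h\Phi(w_1,w_2;\frac12,-\frac12)$. These vectors $v$ lie in a finite set independent of $N$. Express each of them, once and for all, as a combination of vectors $M(f)P_h\Phi(w';\zeta)$ as in \eqref{eq:split}. The total charge of $w'$ is at most
\[ h+\kappa=e_1+e_2+j-\kappa<e_1+e_2-1. \]
By (F3), the contribution of such a vector is a Laurent coefficient, of bounded index, of the function
\[ \rho\longmapsto f\,F(w',w_3,\dots,w_n;c+\rho\zeta,z_3,\dots,z_n). \]
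Apply Cauchy's estimate on $|\rho|=\delta/N$. The morphism $f$ and the transport along at most $k$ turns of this circle are moves of bounded size and bounded norm. So \eqref{eq:low} yields a state of the displayed form for which
\[ \|F\|\ge\exp\bigl(\psi(0)-O(\log^2N)\bigr). \]

We compare its energy with $\psi(0)$. The first term has dropped by at least $N^{1/5}$. If all the new points were at $c$, then neither the second term nor the interactions with $z_3,\dots,z_n$ would increase, because the charge at $c$ has decreased. The gradient of these terms in each new point is $O(\sqrt N+n/\delta)$, so displacements of size $\delta/N$ change them by $O(1)$. The interactions among the new points contribute $O(\epsilon\log^4N)=O(\log^2N)$. The new state therefore has energy at most $\psi(0)-N^{1/5}+O(\log^2N)$. This contradicts \eqref{eq:upper}.
\end{proof}

\begin{lem} \label{lem:size}
Let $R=\max(1,|z_1|,\dots,|z_n|)$. Then $|z_i-z_j|\ge2$ for $i\neq j$, and we have $R=O(\sqrt N\log^2N)$ and $n=O(R)$.
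\end{lem}

\begin{proof}
The first claim holds because $\nu_i\le2$. Hence the third term of the energy vanishes for both $(w;z)$ and $(w;z/2)$. By (F2) and the scale invariance of the norms, $\|F(w;z/2)\|\ge2^{-2N}\|F(w;z)\|$. On the other hand,
\[ E(w;z)-E(w;z/2)\ge\epsilon N\Bigl(\frac{R}{2\sqrt N}-\log N-1\Bigr). \]
Now \eqref{eq:upper} and \eqref{eq:lower} give the bound on $R$. Finally, at least half of the indices satisfy $\nu_i\le3/n$. The corresponding points are at least $\sqrt n$ apart, so $n/2\le(1+2R/\sqrt n)^2$. Thus $n=O(R)$.
\end{proof}

\subsection{Cutting along a tree}

\begin{lem} \label{lem:tree}
The disc $|z|\le R$ contains a tree $\Gamma$ with straight edges and with $m=O(N^{3/4}\log^3N)$ vertices, including all the $z_i$, that has the following properties. Distinct vertices are at least $1$ apart. Edges have length at most $2$. Adjacent edges meet at angles of at least $\pi/3$. The distance from an edge to any vertex or edge that it does not meet is bounded below by a positive absolute constant.
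\end{lem}

\begin{proof}
Take the vertical diameter of the disc and the horizontal chords at heights in $\sqrt R\,\bZ$. Join each $z_i$ to the nearest chord in the direction of the real axis by a vertical segment. By Lemma \ref{lem:size}, the union of these segments is a connected set that can be covered by $O(R^{3/2})$ discs of radius $1/3$. Extend $\{z_i\}$ to a maximal subset of it whose points are at least $1$ apart. This subset has $O(R^{3/2})$ points, and by maximality it is connected by steps of length less than $2$. Let $\Gamma$ be a spanning tree of minimal total length on this subset. Its edges have length at most $2$.

An exchange of edges gives the bound on angles. It also shows that every edge $pp'$ and every other vertex $x$ satisfy $\max(|x-p|,|x-p'|)\ge|p-p'|$. This inequality prevents $x$ from lying on the edge. It also prevents two edges with four distinct ends from meeting, since a convex quadrilateral has an angle of at least $\pi/2$. Our conditions on these three or four points are closed, so compactness gives a uniform lower bound for the distances.
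\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:c2}]
Write $E_0=E(w;z)$. Label the additional vertices of $\Gamma$ by $I$, and insert $\unit$ there. This changes $\|F(w;z)\|$ by a factor $e^{O(m)}=e^{o(N)}$. Choose a root, and write $p'$ for the parent of each other vertex $p$.

\emph{Choosing a channel.} Take a leaf $p$, and let $X_p$ be its current label. Slide it along its edge to distance $1/10$ from $p'$, and decompose the product of the two labels into simple objects. The identity of this product is a sum of boundedly many composites of a projection and an inclusion, and each of these is a move of size $2$. So one of the projections reduces the norm of our vector by at most a bounded factor. Apply it, thereby deleting $p$ and relabelling $p'$. Repeat this until only the root is left. Its label must then be $I$. We obtain a functional $f$ such that
\begin{equation} \label{eq:channel}
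|fF(w;z)|\ge e^{-O(m)}\|F(w;z)\|\ge e^{E_0-o(N)}.
\end{equation}

\emph{Cutting the edges.} Define a configuration $y(\lambda)$ as follows. It contains the vertices of $\Gamma$ with their original labels and insertions. For each edge $pp'$, it also contains the points
\[ p'+\lambda(p-p')/2\ \text{ labelled by }X_p,\qquad p+\lambda(p'-p)/2\ \text{ labelled by }X_p^*. \]
Their difference is $d_p=(1-\lambda)(p'-p)$. We fix an argument of $p'-p$ in $(-\pi,\pi]$. We use it to define powers of $d_p$, and to rotate $\ev$ and $\coev$ into the direction of the edge.

At $\lambda=1/10$, the configuration consists of $m$ small stars with at most $7$ points each, one around each vertex. In the star at $p$, move the points belonging to the children of $p$ radially inwards, and fuse them with $p$, using the same order and the same projections as above. The resulting label is $X_p$, which we pair with $X_p^*$ by $\ev$. At the root, the resulting label is already $I$. Let $\tilde f$ be the product of these $m$ moves. Each of them is a composite of boundedly many fixed morphisms, so $\tilde f$ has norm at most $e^{O(m)}$. We transport $\tilde f$ to other values of $\lambda$. For real $\lambda<1$ close to $1$, the identity $(1\otimes\ev)(\coev\otimes1)=1$, applied along each edge, gives
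\begin{equation} \label{eq:zigzag}
\tilde f\circ\bigotimes_p\coev_{X_p}=f.
\end{equation}
Here the coevaluations are applied in small discs about the midpoints of the edges.

On the edge $pp'$, insert the vectors $a_{l_p},b_{l_p}$ that Lemma \ref{lem:pairs} provides for $X_p$. For $0<\lambda<1$, set
\[ g(\lambda)=\sum_{(l_p)}\ \Bigl(\prod_pd_p^{\,\wt a_{l_p}+\wt b_{l_p}}\Bigr)\ \tilde fF\bigl(w,(a_{l_p},b_{l_p})_p;y(\lambda)\bigr). \]
To remove the branching at $0$ and $1$, put $\lambda=s^k$ and $1-\lambda=t^k$. The interval $[0,1]$ lifts to the arc $s,t\ge0$ on the smooth curve $s^k+t^k=1$. By Lemma \ref{lem:tree}, there is a complex neighbourhood of $[0,1]$, independent of $N$, on which the distances between the points of $y(\lambda)$ are at least a fixed positive multiple of $\min(|\lambda|,|1-\lambda|)$. Choose a Jordan domain $\Omega$ on the curve that contains the arc, and whose closure lies over this neighbourhood. We take it so small that, on its closure, $\lambda$ equals $0$ or $1$ only at the ends of the arc. The domain $\Omega$ is independent of $N$.

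\emph{The end $\lambda=1$.} Expand all the pairs by (F3), regarding the $d_p$ as independent variables. By \eqref{eq:pair}, no negative powers occur, and the constant term replaces each pair by $M(\coev)\unit$. So $g$ is holomorphic in $t$ at $t=0$. By \eqref{eq:zigzag}, we have $g(1)=fF(w;z)$.

\emph{The end $\lambda=0$.} Expand all the stars by (F3). Since $\tilde f$ maps each star to $I$, the function $\tilde fF$ is a sum of terms
\[ \lambda^{\sum_p\wt u_p-\sigma}\,\theta\bigl(P_NY_V((u_p)_p;(p)_p)\bigr),\qquad u_p\in V, \]
where $\sigma=O(m)$ is the total weight of the insertions. If $\sum\wt u_p<N$, then every monomial in the modes of the $u_p$ that contributes to this term lies in $C_2(V)$, by (Q3). Such a term therefore vanishes. Hence $g$ is holomorphic in $s$ at $s=0$, with a zero of order at least $N/2$.

It follows that $g$ extends to a holomorphic function on a neighbourhood of $\overline\Omega$. By the Schwarz lemma, there is a constant $\tau<1$, depending only on $\Omega$, such that
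\begin{equation} \label{eq:schwarz}
|g(1)|\le\tau^{N/2}\max_{\partial\Omega}|g|.
\end{equation}

\emph{The boundary.} Each point of $\partial\Omega$ can be joined to $\lambda=1/10$ by a path in $\overline\Omega$ that stays a fixed distance from the two ends. Taking $\partial\Omega$ smooth, we may assume that these paths have bounded length. By Corollary \ref{cor:transport}, the norm of $\tilde f$ on $\partial\Omega$ is at most $e^{O(m)}$. Expand all insertions in the basis $\cB$. Then $g$ is a sum of $e^{O(m)}$ terms $\tilde fF$, with coefficients of size at most $e^{O(m)}$.

Each of these terms has total charge $O(m)\le N^{4/5}$, so it comes from a state. Its points are uniformly separated and lie in $|z|\le R+2$. Its energy is therefore at most
\[ O(mN^{1/5})+\epsilon N\bigl(\log N+\log q(R+2)\bigr)+O(m)\le E_0+o(N). \]
By \eqref{eq:upper}, we have $|g|\le e^{E_0+o(N)}$ on $\partial\Omega$. Combining this with \eqref{eq:channel} and \eqref{eq:schwarz}, we obtain $1\le\tau^{N/2}e^{o(N)}$. This is false for large $N$.
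\end{proof}

\section{Regularity}

In this section, $T$ is simple and regular, and $V$ has finite index in $T$. By (Q1) and Theorem \ref{thm:c2}, $V$ is $C_2$-cofinite. We may therefore use the category $\cD$ of (Q4), and we suppress its associativity and unit constraints. The modules $M(X)$ lie in $\cD$, since they are semisimple with finite dimensional weight spaces and there are only finitely many simple modules.

\subsection{Projectivity}

The first lemma is a version of McRae's theorem for orbifolds \cite{Mc1}.

\begin{lem} \label{lem:monoidal}
The functor $M:\cC\to\cD$ is braided monoidal and fully faithful.
\end{lem}

\begin{proof}
The intertwining operators $\Phi(-,-;z,0)$ induce natural maps
\[ J_{X,X'}:M(X)\boxtimes M(X')\to M(X\otimes X'). \]
They respect the unit by (F1), associativity by (F3) for three points, and the braiding by the symmetry of $\Phi$. We must show that they are invertible, and we may take $X$ simple.

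Let $i:W\to M(X)\boxtimes M(X^*)$ be the inclusion of the preimage of $M(\coev)V$. By Lemma \ref{lem:pairs}, we have $Ji=M(\coev)p$ for a surjection $p:W\to V$. Define
\[ \alpha_{X'}=\bigl(1\boxtimes M(\ev\otimes1)J_{X^*,X\otimes X'}\bigr)(i\boxtimes1):\ W\boxtimes M(X\otimes X')\to M(X)\boxtimes M(X'). \]
Associativity of $J$ and rigidity give $J_{X,X'}\alpha_{X'}=p\boxtimes1$. So $J_{X,X'}$ is surjective, and $\alpha_I=p\boxtimes1$. Associativity also gives $\alpha_{X'}(1\boxtimes J_{X,X'})=\alpha_I\boxtimes1=p\boxtimes1$. If $\iota$ is the inclusion of the kernel of $J_{X,X'}$, it follows that $\iota\circ(p\boxtimes1)=p\boxtimes\iota=0$. Hence $\iota=0$.

Finally, duality and (F4) give
\[ \Hom(M(X),M(X'))=\Hom(V,M(X'\otimes X^*))=\Hom(X,X').\qedhere \]
\end{proof}

The next proof uses the projector of Kirillov and Ostrik \cite{KO} in the same way as \cite{Mc3}.

\begin{prop} \label{prop:projective}
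$V$ is projective in $\cD$.
\end{prop}

\begin{proof}
By \cite{HKL,CKM}, $T$ is a commutative algebra in $\cD$, and its local modules are modules for the VOA $T$. Here a module with action $\rho$ is called local if $\rho\beta^2=\rho$. By Lemma \ref{lem:monoidal}, $T$ is a simple algebra in a fusion category. By (Q5), it has a separability idempotent $s:V\to T\boxtimes T$.

Let $(W,\rho)$ be any module over the algebra $T$. Since $T$ is commutative, $\rho'=\rho\beta^2$ is a second action, and
\[ \rho'(1\boxtimes\rho)=\rho(1\boxtimes\rho')(\beta\boxtimes1),\qquad\rho(1\boxtimes\rho)=\rho(1\boxtimes\rho)(\beta\boxtimes1). \]
The endomorphism $\Pi=\rho(1\boxtimes\rho')(s\boxtimes1)$ is natural in $W$, and it is the identity when $W$ is local. Separability gives $\Pi\rho'=\rho(1\boxtimes\Pi)$. The displayed identities allow a third copy of $T$ to pass both legs of $s$, which gives $\Pi\rho=\rho(1\boxtimes\Pi)$. Hence $\rho'(1\boxtimes\Pi)=\Pi\rho'=\rho(1\boxtimes\Pi)$, and the image of $\Pi$ is a local submodule.

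Let $D\to V$ be a surjection in $\cD$. The induced surjection $T\boxtimes D\to T$ remains surjective on the image of $\Pi$. Since $T$ is regular, it has a section. The composite $V\to T\to T\boxtimes D\to V\boxtimes D=D$, where the last map comes from the projection $T\to V$, is a section of $D\to V$.
\end{proof}

\subsection{Main Theorem}

The following lemma is the argument of Etingof and Penneys \cite{EP}. We include it because we do not know in advance that $V$ is self-dual.

\begin{lem} \label{lem:ep}
Let $W$ be a simple object of $\cD$, and suppose that there is a surjection $e:X\boxtimes W\to V$ for some $X\in\cD$. Then $W$ is projective.
\end{lem}

\begin{proof}
By Proposition \ref{prop:projective}, $e$ has a section $c$. Define $\tr:\End(W^{\boxtimes n})\to\End(W^{\boxtimes(n-1)})$ by $\tr(f)=(e\boxtimes1)(1_X\boxtimes f)(c\boxtimes1)$. This is a map of bimodules over the endomorphisms of the last $n-1$ factors, and $\tr(1)=1$. Let $\zeta=\tr(\beta_{W,W})\in\End(W)=\bC$.

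Suppose that $\zeta=0$. Let $\sigma_1,\dots,\sigma_{n-1}$ be the braid generators, and put $b_j=\sigma_{j-1}\cdots\sigma_1$ for $1\le j\le n$. For $i<j$, the braid relations give $b_i^{-1}b_j=b_j\sigma_2^{-1}\cdots\sigma_i^{-1}$. This word contains $\sigma_1$ exactly once, so its trace is zero. Suppose that $\sum_jb_j(1\boxtimes f_j)=0$. Applying $\tr(b_i^{-1}\,\cdot\,)$ for $i=1,\dots,n$ in turn, we find that every $f_i$ is zero. By induction, $\dim\End(W^{\boxtimes n})\ge n!$. However, right exactness and (Q4) show that the length of $W^{\boxtimes n}$ grows at most exponentially. Therefore $\zeta\neq0$.

Let $p:D\to W$ be a surjection. Since $V$ is projective, $c$ lifts to $\tilde c:V\to X\boxtimes D$. The map $(e\boxtimes1_D)(1_X\boxtimes\beta_{D,W})(\tilde c\boxtimes1_W):W\to D$ has composite $\zeta$ with $p$. So $p$ splits.
\end{proof}

\begin{thm} \label{thm:main}
Let $T$ be a simple regular VOA with a nonsingular invariant bilinear form, and let $V$ be a conformal subalgebra of finite index. Then $V$ is regular.
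\end{thm}

\begin{proof}
Let $W$ be a simple $V$-module. The symmetries of intertwining operators turn the action of $V$ on $W$ into a nonzero map $W'\boxtimes W\to V'$. It is surjective because $V'$ is simple. Since $V$ is a summand of $T$, the module $V'$ is a summand of $T'\cong T$. By (Q2), multiplication gives a surjection $T\boxtimes V'\to T$, and we compose it with the projection to $V$. We obtain a surjection $T\boxtimes W'\boxtimes W\to V$. By Lemma \ref{lem:ep}, $W$ is projective, and (Q4) shows that $V$ is regular.
\end{proof}

\begin{cor} \label{cor:orbifold}
If $T$ is as in Theorem \ref{thm:main}, then $T^G$ is simple and regular for every finite group $G$ of automorphisms.
\end{cor}

\begin{proof}
Apply the theorem to Example \ref{ex:group}.
\end{proof}

\begin{cor} \label{cor:iff}
Let $V$ be a conformal subalgebra of a strongly rational VOA $T$. The following are equivalent.
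\begin{enumerate}
\item $V$ is strongly rational.
\item $V$ is simple, and $T$ lies in a fusion category of $V$-modules as in Example \ref{ex:tensor}.
\item $V$ has finite index in $T$.
\end{enumerate}
\end{cor}

\begin{proof}
Example \ref{ex:tensor} gives $(1)\Rightarrow(2)\Rightarrow(3)$. If (3) holds, then $V$ is simple, regular and of CFT type. The invariant form of $T$ is nonzero on $\unit$, so its restriction to $V$ is nonsingular.
\end{proof}

\begin{rem}
Without the CFT type condition, $V$ need not be self-dual. For example, let $T=V_{\bZ\alpha}$ with $(\alpha,\alpha)=2$, and add $\frac12\alpha(-2)\unit$ to the usual conformal vector, so that $e^{n\alpha}$ has weight $n^2-n$. By \cite{DM2}, $T$ is self-dual, while the fixed-point subalgebra $V_{2\bZ\alpha}$ of the involution $e^{n\alpha}\mapsto(-1)^ne^{n\alpha}$ is not. The assertion in \cite{CM} that $T^G$ is self-dual therefore requires that $G$ preserve the form.
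\end{rem}

\section{Application: the coset rationality problem}

Let $T$ be a simple VOA of CFT type. Let $A$ be a vertex subalgebra that is strongly rational for a conformal vector $\omega_A\in T_2$ with $L(1)\omega_A=0$. Its commutant $C=\Hom_A(A,T)$ is a VOA of CFT type with conformal vector $\omega-\omega_A$ \cite{FZ}. We will construct a fusion system over $C$ by dividing the correlation functions of $T$ by those of $A$.

Let $\cA$ be the category of finitely generated $A$-modules, and let $\Psi$ denote its correlation functions from Example \ref{ex:tensor}. We use the following form of the factorization and sewing theorems in genus zero \cite{DGT,G}. Every $A$-conformal block $X_1\otimes_\bC\dots\otimes_\bC X_n\to\overline W$, with the $X_i$ inserted at the points $z_i$ and $W'$ at $\infty$, equals $\phi\circ\Psi(-;z)$ for a unique $\phi\in\Hom_A(X_z,W)$.

Let $\cC$ be the category obtained from $\cA$ by reversing all arrows and inverting the associativity and braiding constraints. Put $M(X)=\Hom_A(X,T)$. This is a functor from $\cC$ to $C$-modules. Since $A$ is regular, $T=\bigoplus_XX\otimes_\bC M(X)$, where $X$ runs over the simple $A$-modules. The weights of these $X$ are rational, so the weight conditions in Definition \ref{def:system} hold. Each eigenspace $T_{[h]}=\bigoplus_XX\otimes_\bC M(X)_h$ of $L^C(0)$ is an object of $\cA$.

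Let $w_i\in M(X_i)$. As a function of $x_i\in X_i$, the component of $Y_T(w_1x_1,\dots,w_nx_n;z)$ in $\overline{T_{[h]}}$ is an $A$-conformal block. So there is a unique $\Phi(w;z)\in\overline{M(X_z)}$ such that
\begin{equation} \label{eq:divide}
Y_T(w_1x_1,\dots,w_nx_n;z)=\Phi(w;z)\,\Psi(x;z)\qquad\text{for all }x_i\in X_i.
\end{equation}

\begin{lem} \label{lem:coset-system}
These data satisfy the conditions on $\Phi$ in Definition \ref{def:system}, including (F1)--(F3).
\end{lem}

\begin{proof}
Multilinearity, naturality and symmetry follow from uniqueness in \eqref{eq:divide}. Near any given $z$, finitely many matrix coefficients of \eqref{eq:divide} form an invertible linear system for $P_h\Phi$. Hence $\Phi$ is holomorphic. Conditions (F1) and (F2) follow from the same properties of $Y_T$ and $\Psi$, together with $L(n)=L^A(n)+L^C(n)$.

For (F3), scale the cluster by $\lambda$. Solving such a linear system shows that $P_h\Phi$ is a convergent Laurent series in $\lambda^{1/k}$ with a finite principal part. It is also the only formal series of this kind that satisfies \eqref{eq:divide}. Now expand the left side of \eqref{eq:divide} by (F3) for $Y_T$, apply \eqref{eq:divide} to both the inner and the outer function, and recombine by (F3) for $\Psi$. This shows that the formal series on the right side of (F3) for $\Phi$ also satisfies \eqref{eq:divide}. So the two series agree.
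\end{proof}

By (Q2) and \eqref{eq:divide}, the system has the following generation property. If $X$ and $X'$ are simple and $0\neq w\in M(X)$, then
\begin{equation} \label{eq:generate}
M(X')=\operatorname{span}\{M(f)P_h\Phi(a,w;1,0)\ :\ Z\in\cC,\ a\in M(Z),\ f:Z\otimes X\to X'\}.
\end{equation}

\begin{lem} \label{lem:semisimple}
Every $M(X)$ is a semisimple $C$-module.
\end{lem}

\begin{proof}
Fix $h\ge0$, and consider the functor $M_{\le h}$. For $Z\in\cC$, let $\cE(Z)$ be the space of natural transformations $M_{\le h}(-)\to M_{\le h}(Z\otimes-)$ spanned by
\[ w\longmapsto P_i\Phi(a,P_jw;1,0),\qquad a\in M(Z),\quad i,j\le h. \]
This space is finite dimensional and functorial in $Z$. The space $\cE(I)$ is spanned by the truncated modes of $C$, and it contains the projections $P_i$ and the identity.

We claim that composition maps $\cE(Z)\times\cE(Z')$ into $\cE(Z\otimes Z')$. The transformation $w\mapsto P_i\Phi(a,a',P_jw;x,y,0)$ lies in $\cE(Z\otimes Z')$ when $x$ is close to $y$, by (F3). By analytic continuation, it lies there for all $x>y>0$. The same then holds for its Laurent coefficients at $y=0$. By (F3), these coefficients are the required composites.

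Thus $\cE$ is a lax monoidal functor from $\cC$ to finite dimensional vector spaces. Equivalently, $\cE(Z)=\Hom(Z^*,\mathsf E)$ for an algebra $\mathsf E$ in $\cC$. The ideals of $\mathsf E$ correspond to the subfunctors of $\cE$ that are stable under composition on both sides. The images of the elements of a nonzero ideal generate a nonzero subfunctor of $M_{\le h}$ that is stable under $\cE$. By \eqref{eq:generate}, this subfunctor is all of $M_{\le h}$. Consequently, no nonzero ideal is nilpotent. By (Q5), the algebra $\End_{\mathsf E}(\mathsf E)$ is semisimple, and hence so is $\cE(I)$.

Let $W\subseteq M(X)$ be a $C$-submodule. For each $h$, the projections $M(X)_{\le h}\to W_{\le h}$ that commute with the truncated modes form a nonempty finite dimensional affine space. These spaces form an inverse system under restriction. Its limit is nonempty, since the images in each term stabilize. An element of the limit is a $C$-module projection onto $W$.
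\end{proof}

\begin{prop} \label{prop:coset-index}
The VOA $C$ is simple, its commutant $\tilde A$ is strongly rational, and $\tilde A\otimes C$ has finite index in $T$.
\end{prop}

\begin{proof}
The $C$-module $C$ is semisimple by Lemma \ref{lem:semisimple}, and it is indecomposable because $C_0=\bC\unit$. So $C$ is simple. The same lemma shows that $T$ is a semisimple $C$-module. Its isotypic component of type $C$ is the subalgebra $\tilde A\otimes C$, and the projection onto this component is a map of $\tilde A\otimes C$-modules.

Let $u$ be a nonzero element of an ideal of $\tilde A\otimes C$. By (Q2) and skew-symmetry, $\unit$ is a linear combination of vectors $L(-1)^iu_jv$ with $v\in T$. Applying the projection, we see that $\unit$ lies in the ideal. Hence $\tilde A$ is simple. A simple non-negatively graded conformal extension of a strongly rational VOA is strongly rational \cite{CMSY}, so $\tilde A$ is strongly rational. Its commutant is again $C$. We may therefore replace $A$ by $\tilde A$ throughout the construction.

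Now $\Hom_C(C,T)=A$, so $C$ does not occur in $M(X)$ for simple $X\neq I$. The last part of (F4) follows from \eqref{eq:generate} with $X'=I$ and the symmetry of $\Phi$. Together with Lemmata \ref{lem:coset-system} and \ref{lem:semisimple}, this shows that we have a fusion system over $C$.

Take its tensor product with the system $(\cA,\Psi)$. The result is a fusion system over $A\otimes C$, whose category is the Deligne product of $\cA$ and $\cC$, and which assigns $X\otimes_\bC M(X')$ to the object $(X,X')$. The module $T$ corresponds to $B=\bigoplus_X(X,X)$. Finally, take $n=2$ in \eqref{eq:divide}, and insert a decomposition of $X_z$ into simple objects between $\Phi$ and $\Psi$. This expresses the vertex operator of $T$ in the form required by Definition \ref{def:index}.
\end{proof}

\begin{thm} \label{thm:coset}
Let $T$ be a simple $C_2$-cofinite VOA of CFT type, and let $A$ be a vertex subalgebra that is strongly rational for a conformal vector $\omega_A\in T_2$ with $L(1)\omega_A=0$. Then the commutant $C$ of $A$ is simple and $C_2$-cofinite. If $T$ is strongly rational, then so is $C$.
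\end{thm}

\begin{proof}
By Proposition \ref{prop:coset-index} and Theorem \ref{thm:c2}, $C$ is simple and $\tilde A\otimes C$ is $C_2$-cofinite. The $C_2$-quotient of a tensor product is the tensor product of the $C_2$-quotients, so $C$ is $C_2$-cofinite.

Suppose that $T$ is strongly rational. Then $\tilde A\otimes C$ is regular by Theorem \ref{thm:main}. A surjection of $C$-modules therefore splits after tensoring with $\tilde A$, and applying $\Hom_{\tilde A}(\tilde A,-)$ gives a splitting over $C$. By (Q4), $C$ is regular. The invariant form of $T$ restricts to a nonzero invariant form on the simple VOA $C$, so $C$ is self-dual.
\end{proof}

Once $C$ is known to be $C_2$-cofinite, the last step also follows from McRae's theorem \cite{Mc4}. We close with the Goddard--Kent--Olive cosets. Write $L_a(\mathfrak g)$ for the simple affine VOA of level $a$.

\begin{cor}
Let $\mathfrak g$ be a simple Lie algebra, and let $a_1,\dots,a_r$ be positive integers. Then the commutant of the diagonal subalgebra $L_{a_1+\dots+a_r}(\mathfrak g)$ in $L_{a_1}(\mathfrak g)\otimes\dots\otimes L_{a_r}(\mathfrak g)$ is strongly rational. So is the commutant in $L_{a_1}(\mathfrak g)$ of the subalgebra generated by any semisimple Lie subalgebra of $\mathfrak g$.
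\end{cor}

\begin{proof}
The ambient algebras and the subalgebras are integrable, so they are tensor products of simple affine VOAs of positive integer level. They are therefore strongly rational, and the Sugawara vectors satisfy the hypothesis of Theorem \ref{thm:coset}.
\end{proof}

\end{document}
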